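# Puig's finiteness conjecture for abelian 2-groups and for controlled 2-blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the blocks of finite groups with a given abelian defect 2-group have only finitely many source algebras. The same holds for controlled 2-blocks, in particular nilpotent 2-blocks, with any given defect group. We also reduce Puig's finiteness conjecture at the prime 2 to isolated blocks of groups of Lie type. The proofs use the classification of finite simple groups.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic 2. Let $\mathcal O$ be $k$ or a complete discrete valuation ring with residue field $k$. Fix a finite 2-group $D$.

Donovan's conjecture says that the blocks with defect group $D$ lie in finitely many Morita equivalence classes. Puig's finiteness conjecture [Th, §38] says that their source algebras lie in finitely many isomorphism classes of interior $D$-algebras.

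Puig's conjecture implies Donovan's, and it asks for more. For example, all nilpotent blocks with defect group $D$ are Morita equivalent. Their source algebras are $\operatorname{End}(V)\otimes\mathcal OD$ with $V$ an endopermutation module, and for noncyclic $D$ there are infinitely many candidates for $V$.

**Previous results on Donovan's conjecture.** Eaton and Livesey [EL1] proved it over $k$ for abelian 2-groups of rank at most 4 or order at most 64. It was then proved for all abelian 2-groups, over $k$ in [EL2] and over $\mathcal O$ in [EEL]. Some families of controlled 2-blocks are classified up to Morita equivalence in [Ea, Ga]. Two recent preprints [OA] claim the conjecture for all defect groups and all primes. We use none of these results.

**Previous results on Puig's conjecture.** It is known for cyclic defect groups [Li1] and for the Klein four group [CEKL]. It is also known for some restricted families, such as blocks of symmetric groups [Pu2] and principal tame blocks [KLS]. See [KLTY] for a recent account and for blocks of maximal defect with dihedral defect groups. To my knowledge it was open for $C_4\times C_2$, for $C_2^3$, and for nilpotent 2-blocks.

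**New results.** A block with defect group $D$ and fusion system $\mathcal F$ is *controlled* if $\mathcal F=N_{\mathcal F}(D)$. Blocks with abelian defect groups are controlled, and so are nilpotent blocks.

**Theorem A.** *Let $D$ be any finite 2-group. Up to isomorphism of interior $D$-algebras, there are only finitely many source algebras of controlled blocks of group algebras $\mathcal OG$ with defect group $D$. The same holds for the blocks with defect group $D$ that cover a controlled block of a normal subgroup with solvable quotient.*

**Corollary.**

1. *Puig's conjecture holds for every abelian 2-group. More generally, it holds for every resistant 2-group, that is, one which is normal in every saturated fusion system on it. Examples are $Q_8$ and the Suzuki 2-groups.*
2. *Only finitely many vertex–source pairs occur for simple modules in controlled blocks with defect group $D$. In particular, only finitely many endopermutation $kD$-modules arise from nilpotent blocks.*

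Part 2 follows because a source algebra determines the vertices and sources of the simple modules.

Let $\mathbf G$ be a simple, simply connected algebraic group in odd characteristic with a Frobenius endomorphism $F$. Put $\bar G=\mathbf G^F/O_2(Z(\mathbf G^F))$. We call $(\bar G,c)$ an *isolated pair* if $c$ is the image of a 2-block of $\mathbf G^F$ whose semisimple label is isolated. In classical types this forces $c$ to be the principal block.

**Theorem B.** *Puig's conjecture holds for all finite 2-groups if and only if it holds for the blocks $c$ of the groups $\bar G\rtimes P$, where $(\bar G,c)$ is an isolated pair and $P$ is a 2-group of automorphisms fixing $c$.*

It suffices to bound the dimension of the source algebra (§2). We do this through an equivariant version of that dimension (§3). The main step (§4) shows that an equivariant Bonnafé–Rouquier equivalence has an endopermutation source of order at most 2 in the Dade group. Controlled isolated blocks are treated in §5, and the theorems are proved in §6.

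## 2. Preliminaries

We work over $k$ and identify blocks with their idempotents. Write $\delta(b)$ for the order of the defect groups of $b$, and $s(G,b)$ for the dimension of its source algebras. Brauer quotients are written $M(R)$. For standard block theory see [Th, Li2]. In particular, the Fong–Reynolds correspondence preserves source algebras, and hence fusion systems.

We use the following results.

**(T1)** [CEKL] A block with Klein four defect group $Q$ has source algebra $kQ$, $kA_4$ or $B_0(kA_5)$. These have dimensions $4$, $12$, $44$, and their simple modules have dimensions $(1)$, $(1,1,1)$, $(1,2,2)$. Also, a block with defect group $Q$ of order at most 2 has source algebra $kQ$.

**(T2)** [Pu3, §7], [Li2, §9.11] Suppose a bimodule with vertex $R$ and endopermutation source $V$ induces a Morita equivalence between $kGb$ and $kHc$. Then $R$ projects isomorphically onto defect groups of both blocks, and the fusion systems are isomorphic. Moreover, a source algebra of $b$ embeds in the tensor product of $\operatorname{End}_k(V)$ with a source algebra of $c$. Thus $s(G,b)\le(\dim V)^2s(H,c)$.

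**(T3)** [Pu1, Da2] The Dade group of a 2-group $P$ is finitely generated. Only finitely many endotrivial classes restrict trivially to all elementary abelian subgroups. For elementary abelian $P$, the endotrivial classes are those of the $\Omega^a(k)$.

By (T3) there is a number $\tau(n)$ bounding $(\dim V)^2$ for all indecomposable endopermutation $kP$-modules $V$ with vertex $P$ and torsion class, where $|P|\le n$.

**(T4)** [BKL, Theorem 1.1]; compare [Kü]. The automorphisms of a finite group $N$ fixing a block $b$ induce a subgroup of $\operatorname{Out}(kNb)$ whose order is bounded in terms of $\delta(b)$.

The next statement is due to Puig (see [Th, §38]). We include a proof.

**Proposition 2.1.** *There are only finitely many source algebras over $\mathcal O$ with a given defect group $D$ and a given rank.*

*Proof.* A source algebra over $\mathcal O$ is determined by its reduction to $k$ [Th, (38.8)], so let $\mathcal O=k$. Put $R=kD$. A source algebra $A$ is a permutation $R$-$R$-bimodule, so we may fix its underlying bimodule $X$.

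Let $\mathcal M\subseteq\operatorname{Hom}_{R\text{-}R}(X\otimes_RX,X)$ be the variety of associative multiplications. The group $\operatorname{Aut}_{R\text{-}R}(X)$ acts on $\mathcal M$. Source algebras in the same orbit are isomorphic as interior $D$-algebras.

Consider the relative Hochschild complex $\operatorname{Hom}_{R\text{-}R}(A^{\otimes_R\bullet},A)$. The tangent space of $\mathcal M$ at $A$ consists of 2-cocycles. The image of the differential of the orbit map is the space of 2-coboundaries.

The $A$-$A$-bimodule $A$ is a summand of $A\otimes_RA$ [Li2, §6.4]. So the relative bar resolution splits, and every 2-cocycle is a coboundary. Hence the orbit of $A$ is dense in an irreducible component of $\mathcal M$. There are only finitely many such orbits. ∎

## 3. An equivariant dimension

Let a 2-group $P$ act on a finite group $N$. Call an idempotent $i$ *$P$-local* if it is primitive in $(kN)^P$ and $\operatorname{Br}_P(i)\ne0$. Such an idempotent lies in a $P$-stable block. Put
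$$w_P(N,b)=\max\{\dim ikNi : i\in kNb\text{ is }P\text{-local}\},$$
with $\max\emptyset=0$. Let $w_n(N,b)$ be the maximum of $w_P(N,b)$ over all actions of 2-groups of order at most $n$. If $P$ is a defect group of $b$ acting by conjugation, then $w_P(N,b)=s(N,b)$.

The Cartan matrix is symmetric and positive definite. So for idempotents $e,f\in kN$,
$$\dim ekNf\le\max(\dim ekNe,\ \dim fkNf).\tag{1}$$

**Lemma 3.1.** *In (a) and (b), let $N\trianglelefteq G$, and let $B$ be a block of $G$ with defect group $D$ covering the block $b$ of $N$.*

(a) *Suppose $G/N$ is a 2-group and $P\le G$. A $P$-local idempotent $i\in kNb$ is $P$-local in $kG$, and the left module $kGi$ is a summand of $kGi_0$ for a source idempotent $i_0$ of $B$. Hence $w_P(N,b)\le s(G,B)$. If $b$ is $G$-stable, then $s(G,B)=|G:N|\,w_D(N,b)$.*

(b) *If $j\in(kN)^D$ is an idempotent with $\operatorname{Br}_D(jB)\neq0$, then $s(G,B)\le|G:N|\dim jkNj$. In particular, $s(G,B)\le|G:N|\,w_D(N,b)$ if $b$ is $G$-stable.*

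(c) *If $|P|\le n$ and $P$ permutes the factors of $N=N_1\times\dots\times N_t$, then $w_P(N,b_1\otimes\dots\otimes b_t)\le\prod_a w_n(N_a,b_a)$.*

*Proof.* (a) The $k[G\times P]$-module $kGi$ is induced from the indecomposable $k[(N\times1)\Delta P]$-module $kNi$. It is indecomposable by Green's theorem. Every local pointed group on $kGB$ is contained in a defect pointed group, which gives the second assertion. If $b$ is stable, then $G=ND$, and the formula follows.

(b) The idempotent $jB$ has a source idempotent as a summand. Now apply (1) to the summands $jkN({}^gj)g$ of $jkGj$.

(c) We may assume that the block is $P$-stable. Let $P_a$ be the stabiliser of $N_a$. For one $a$ in each orbit, decompose $b_a$ into orthogonal primitive idempotents of $(kN_a)^{P_a}$. Transport this decomposition along the orbit.

The block is then a sum of orthogonal idempotents $e=i_1\otimes\dots\otimes i_t$ permuted by $P$. Nontrivial orbit sums are killed by $\operatorname{Br}_P$. So each $P$-local idempotent is conjugate to a summand of a fixed $e$ with $\operatorname{Br}_P(e)\ne0$. The support of $e$ contains a $P$-fixed element, so each $i_a$ is $P_a$-local. ∎

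**Lemma 3.2.** *Let $Z\le Z(N)$ be a $P$-stable 2-subgroup, and let $\bar b$ be the image of $b$ in $k[N/Z]$. Then $w_P(N,b)\le|Z|\,w_P(N/Z,\bar b)$. In particular $s(N,b)\le|Z|\,s(N/Z,\bar b)$.*

*Proof.* Let $i$ be $P$-local. Since $ikNi$ is free over $kZ$, it suffices to show that $\bar i$ is $P$-local.

Put $X=N\rtimes P$ and $M=kNi$. This is an indecomposable 2-permutation $kX$-module. We must show that the module of coinvariants $\bar M=M_Z$ is indecomposable over $\bar X=X/Z$, and that $\bar M(P)\neq0$.

By [Br], the number of indecomposable summands of $M$ with vertex $S$ equals the number of indecomposable projective summands of the $k[N_X(S)/S]$-module $M(S)$. The same applies to $\bar M$. Only subgroups meeting $N$, respectively $\bar N$, trivially contribute.

For such a subgroup $\bar S\le\bar X$, let $S$ run over the subgroups of $X$ mapping isomorphically onto it. The natural map $(\bigoplus_SM(S))_Z\to\bar M(\bar S)$ is an isomorphism. Indeed, it suffices to check this for $kN$, and each lift of an $\bar S$-fixed element of $\bar N$ is fixed by exactly one $S$. Therefore
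$$\bar M(\bar S)\cong\bigoplus_{S\text{ up to conjugacy}}\operatorname{Ind}_{\overline{N_X(S)}}^{N_{\bar X}(\bar S)}M(S)_{C_Z(S)}.\tag{2}$$

Both operations in (2) preserve the number of indecomposable projective summands, taken modulo $S$:

- An element of odd order in $N_{\bar X}(\bar S)$ lies in $C_{\bar N}(\bar S)$, and its unique lift of odd order centralises $S$. So $\overline{N_X(S)}$ contains $O^2(N_{\bar X}(\bar S))$, and Green's theorem applies to the induction.
- For a $kY$-module $U$, the number in question is the length of $\operatorname{soc}(kY)U$. Suppose $U$ is free over a normal 2-subgroup $Z_0$, and let $\nu$ be the sum of the elements of $Z_0$. Then $U_{Z_0}\cong\nu U$ and $\operatorname{soc}(kY)=\operatorname{soc}(k[Y/Z_0])\nu$. This applies to $U=M(S)$ and $Z_0=C_Z(S)$.

Summing over the classes of subgroups shows that $\bar M$ is indecomposable. Formula (2) also gives $\bar M(P)\ne0$. ∎

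**Lemma 3.3.** *If $b$ has defect zero, then $w_n(N,b)\le\tau(n)$.*

*Proof.* Suppose $P$ fixes $b$ and $\operatorname{Br}_P(b)\ne0$. Then $kNb$ is the endomorphism algebra of an endopermutation $kP$-module, with Dade class $v$, say. For $P$-local $i$ we have $ikNi\cong\operatorname{End}_k(V)$, where $V$ is the indecomposable representative of $v$. We show by induction on $|P|$ that $v$ is torsion.

For $1\ne Q\le P$, the algebra $(kNb)(Q)=kC_N(Q)\operatorname{Br}_Q(b)$ is a matrix algebra. So it is a block of defect zero, acted on by $N_P(Q)/Q$. Its class is torsion by induction. Hence some nonzero multiple of $v$ is endotrivial.

Let $E\le P$ be a Klein four group. The block $b$ of $N\rtimes E$ has defect group $E$ and one simple module. By (T1) and Lemma 3.1(a), $w_E(N,b)=1$. So $v$ restricts trivially to $E$. Now (T3) shows that $v$ is torsion. ∎

The next argument adapts ideas of Dade [Da1] and Külshammer [Kü].

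**Lemma 3.4.** *Let $N\trianglelefteq G$, and suppose $G/N$ has a solvable normal subgroup of index at most $t$. Let $B$ be a block of $G$ with $\delta(B)\le n$. Then*
$$s(G,B)\le\kappa(n,t)\,w_D(N,b)$$
*for some defect group $D$ of $B$ and some block $b$ covered by $B$. Here $\kappa(n,t)$ depends only on $n$ and $t$.*

*Proof.* By Fong–Reynolds, we may assume that $B$ covers a unique block of each normal subgroup containing $N$.

Let $G_1/N$ be the solvable normal subgroup. If $H_2/H_1$ is a chief factor of $G$ above $N$ of 2-power order, then stability gives $H_2=(D\cap H_2)H_1$. So $|G_1/N|_2\le n$.

Put $K/N=O_{2'}(G_1/N)$. The subgroup $O_2(G_1/K)$ contains its centraliser in $G_1/K$, so $|G_1:K|\le n\cdot n!$. Let $K_0$ consist of the elements of $K$ acting on $kNb$ by inner automorphisms. Then $K_0\trianglelefteq G$, and $|G:K_0|$ is bounded in terms of $n$ and $t$ by (T4).

Put $m=|K_0:N|$, an odd number. Let $\Gamma$ be the group of homogeneous units of the $K_0/N$-graded algebra $kK_0b$ that commute with $kNb$. It is a central extension of $K_0/N$ by $Z(kNb)^\times$. By transfer, $x\mapsto x^m$ is a homomorphism $\Gamma\to Z(kNb)^\times$. Its restriction to $Z(kNb)^\times$ is surjective, with kernel $\mu_m(k)$.

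The kernel $\hat K$ of this homomorphism is therefore a $D$-stable group of odd order $m^2$ mapping onto $K_0/N$. Its span $T$ is a direct factor of $k\hat K$, and $kK_0b\cong kNb\otimes T$ as $D$-algebras.

Choose primitive idempotents $j_1\in(kNb)^D$ and $j_2\in T^D$ with $\operatorname{Br}_D(j_1j_2B)\ne0$. Both are $D$-local. All blocks of $\hat K$ have defect zero. So Lemmas 3.1(b) and 3.3 give
$$s(G,B)\le|G:K_0|\,\tau(n)\,w_D(N,b).\qquad∎$$

By Alperin's fusion theorem, a block of $G$ is controlled if and only if, for each of its Brauer pairs $(R,e)$, the group $\operatorname{Aut}_G(R,e)=N_G(R,e)/C_G(R)$ has a normal Sylow 2-subgroup.

**Lemma 3.5.** *Let $N\trianglelefteq G$, and let the block $B$ of $G$ cover the block $b$ of $N$.*

(a) *If $B$ is controlled, so is $b$.*

(b) *If $b$ is controlled and $|G:N|$ is odd, then $B$ is controlled.*

(c) *If $Z\le Z(G)$ is a 2-group, then $B$ is controlled if and only if its image in $k[G/Z]$ is.*

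*Proof.* (a) Let $(R,f)$ be a $b$-Brauer pair. The bimodule $kNb$ is a summand of $kGB$, so there is a $B$-Brauer pair $(R,e)$ with $ef\ne0$. It suffices to show that every 2-element $x\in N_N(R,f)$ fixes $e$. For then the 2-elements of $\operatorname{Aut}_N(R,f)$ generate a 2-group.

Put $C=C_N(R)$, and let $I$ be the stabiliser of $f$ in $C_G(R)$. The algebra $\Lambda=(kIf)^C$ is $I/C$-graded, with local identity component $Z(kCf)$. Its homogeneous non-units span a nilpotent ideal $J$, and the homogeneous components of $\Lambda/J$ have dimension at most 1.

Since $[x,I]\le C$, the 2-element $x$ preserves each component. So it acts trivially on $\Lambda/J$. It therefore fixes the central idempotent $ef$ of $\Lambda$, and hence fixes $e$.

(b) Let $(R,e)$ be a $B$-Brauer pair, so that $R\le N$. Let $f$ be a block of $C_N(R)$ covered by $e$. Then $(R,f)$ belongs to a conjugate of $b$. By the Frattini argument, $\operatorname{Aut}_G(R,e)\le\operatorname{Aut}_G(R,f)$. The latter group contains $\operatorname{Aut}_N(R,f)$ as a normal subgroup of odd index.

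(c) If $B$ has fusion system $\mathcal F$, its image has fusion system $\mathcal F/Z$. ∎

## 4. Reduction to isolated blocks

### Results from Deligne–Lusztig theory

Let $\mathbf H$ be connected reductive in odd characteristic, with an endomorphism $F$ some power of which is a Frobenius endomorphism. Every 2-block of $\mathbf H^F$ lies in the Broué–Michel series of a pair $(\mathbf S,\theta)$. Here $\mathbf S$ is an $F$-stable maximal torus and $\theta$ is a character of $\mathbf S^F$ of odd order.

Through the norm map we view $\theta$ as a character of the cocharacter lattice of $\mathbf S$. Let $\Phi^\vee$ be the set of coroots, and put $\Psi=\Phi^\vee\cap\ker\theta$. The series is isolated if $\mathbb Q\Psi=\mathbb Q\Phi^\vee$.

Suppose $Z(\mathbf H)/Z(\mathbf H)^\circ$ is a 2-group. Then semisimple elements of odd order in the dual group have connected centralisers. So the stabiliser of $\theta$ in the Weyl group is $W(\Psi)$, and the pairs in the series of $(\mathbf S,\theta)$ are its geometric conjugates.

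Now let $\mathbf H=\mathbf X^\circ$ for a possibly disconnected reductive group $\mathbf X$ on which $F$ acts. Let $\mathbf U\rtimes\mathbf N$ be a parabolic subgroup of $\mathbf X$ with $F$-stable Levi complement $\mathbf N$, and put $\mathbf L=\mathbf N^\circ$. Assume that:

- $\mathbf S\le\mathbf L$, and the stabiliser of $\theta$ in the Weyl group of $\mathbf H$ lies in the Weyl group of $\mathbf L$;
- the idempotent $f\in k\mathbf L^F$ of the series of $(\mathbf S,\theta)$ is $\mathbf N^F$-stable.

Put
$$\tilde{\mathbf Y}=\{g\mathbf U\in\mathbf X/\mathbf U: g^{-1}F(g)\in\mathbf U\,F(\mathbf U)\},\qquad\mathbf Y=\tilde{\mathbf Y}\cap\mathbf H/\mathbf U.$$
These varieties are smooth, and $\mathbf X^F\times\mathbf N^F$ acts on $\tilde{\mathbf Y}$. Let $\mathrm G\Gamma_c$ denote Rickard's bounded complex of 2-permutation modules computing cohomology with compact support [Ri].

**(D1)** [BR, §11] $H^*_c(\mathbf Y,k)f$ is concentrated in degree $\dim\mathbf Y$. It induces a Morita equivalence between the series of $(\mathbf S,\theta)$ in $\mathbf L^F$ and in $\mathbf H^F$.

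**(D2)** [BDR] Let $R\le\mathbf X^F\times\mathbf N^F$ be a 2-subgroup. If $\tilde{\mathbf Y}^R$ is empty, then $(\mathrm G\Gamma_c(\tilde{\mathbf Y},k)f)(R)$ is acyclic. Otherwise $\tilde{\mathbf Y}^R$ has pure dimension $d_R$, say, and this complex has cohomology only in degree $d_R$.

In detail, (D2) is obtained as follows. The Brauer quotient of Rickard's complex is the complex of the fixed variety [Ri]. By [BDR, Lemma 3.7 and Proposition 3.4(e)], we may take $R$ diagonal, and the fixed variety is then a Deligne–Lusztig variety of $C_{\mathbf X}(R)$. By [BDR, Proposition 4.11 and Theorem 4.14], $\operatorname{Br}_R(f)$ is a sum of idempotents of series to which (D1) applies in $C^\circ_{\mathbf X}(R)$.

**(D3)** [Bo]; see also [BDR, Appendix]. Suppose all Brauer quotients of a bounded complex of 2-permutation modules have cohomology only in degree 0. Then the complex is homotopy equivalent to a 2-permutation module in degree 0.

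### The reduction

**Proposition 4.1.** *Let $\mathbf G$, $F$ and $\bar G$ be as in §1, with $\mathbf G^F$ the universal cover of a simple group. Let $b$ be a block of $\bar G$ with $\delta(b)\le n$. Suppose $w_{n^2}(\bar K,c)\le\omega$ for all isolated pairs $(\bar K,c)$ with $\delta(c)\le n$. If $b$ is controlled, suppose this only for controlled $c$. Then $w_n(\bar G,b)$ is bounded in terms of $n$ and $\omega$.*

*Proof.* Let $P\le\operatorname{Aut}(\bar G)=\operatorname{Aut}(\mathbf G^F)$ be a 2-group of order at most $n$, and let $j\in k\bar Gb$ be $P$-local.

**Step 1. An extension of odd index.** Let $\mathcal A$ be the group of abstract automorphisms of $\mathbf G$ generated by its bijective endomorphisms. We use three facts from [GLS, §§1.15, 2.5].

- $\operatorname{Aut}(\mathbf G^F)=C_{\mathcal A}(F)/\langle F\rangle$.
- There is a homomorphism $\deg:\mathcal A\to\mathbb Z$ whose kernel consists of the algebraic automorphisms. Elements of positive degree are morphisms.
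- $\mathcal A=\operatorname{Inn}(\mathbf G)\rtimes\mathcal A_0$, where $\mathcal A_0$ stabilises a maximal torus.

Let $\mathbf T$ be a copy of this torus, on which $\mathcal A$ acts through $\mathcal A_0$. Let $Z_0$ be the odd part of $Z(\mathbf G)$, a cyclic group. Put
$$\mathbf H=(\mathbf G\times\mathbf T)/\{(z,z^{-1}):z\in Z_0\}.$$
Then $\mathcal A$ acts on $\mathbf H$, and $Z(\mathbf H)/Z(\mathbf H)^\circ$ is a 2-group.

Put $H=\mathbf H^F$, $Z=O_2(Z(\mathbf H)^F)$ and $X=H\rtimes P$. Bars will denote images modulo $Z$. By Lang's theorem, $\bar G$ is normal of odd index in $\bar H$, and $\bar H/\bar GZ(\bar H)$ is cyclic. So simple $k\bar H$-modules restrict to $\bar G$ without multiplicities.

By Krull–Schmidt, the $k[\bar G\rtimes P]$-module $k\bar Gj$ is a summand of $k\bar Hi$ for some primitive idempotent $i\in(k\bar H)^P$. Taking Brauer quotients shows that $i$ is $P$-local. Its block $\bar B$ is $P$-stable and covers $b$. We have $\delta(\bar B)=\delta(b)$, and $\bar B$ is controlled if $b$ is, by Lemma 3.5(b). As a block of $\bar X$, it has defect groups of order at most $n^2$.

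A source idempotent annihilates no simple module of its block. So by Lemma 3.1(a), the composition length of $k\bar Xi$ is at most $s(\bar X,\bar B)$. The same bound then holds for $k\bar Hi$. By the Brauer–Feit theorem, $b$ has at most $n^2$ simple modules. Hence $k\bar Gj$ has length at most $n^2s(\bar X,\bar B)$, and
$$\dim jk\bar Gj\le n^4s(\bar X,\bar B)^2.$$
It remains to bound $s(\bar X,\bar B)$. Let $B$ be the block of $H$ lifting $\bar B$.

**Step 2. Making the action algebraic.** We use restriction of scalars, an idea of Digne used by Ruhstorfer [Ru].

Let $\hat P$ be the preimage of $P$ in $C_{\mathcal A}(F)$. Rescale $\deg$ so that it maps $\hat P$ onto $\mathbb Z$. Put $m=\deg F$ and $P_0=\hat P\cap\ker\deg$. Embed $\hat P$ in $P\times\mathbb Z$ by $a\mapsto(a\langle F\rangle,\deg a)$, and set
$$\mathbf H_1=\{\varphi:P\times\mathbb Z\to\mathbf H\mid\varphi(ax)=a(\varphi(x))\text{ for all }a\in\hat P,\ x\in P\times\mathbb Z\}.$$
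The group $P\times\mathbb Z$ acts by right translation.

Restriction to $P\times0$ identifies $\mathbf H_1$ with the group of $P_0$-equivariant maps $P\to\mathbf H$. This is an algebraic group isomorphic to $\mathbf H^m$, on which $P$ acts algebraically. The generator of $\mathbb Z$ acts as a morphism $F_1$ commuting with $P$. It permutes the $m$ factors cyclically, and $F_1^m$ acts as $F$ on each. Evaluation at the identity is a $P$-equivariant isomorphism $\mathbf H_1^{F_1}\to H$.

From now on we write $(\mathbf H,F)$ for $(\mathbf H_1,F_1)$. Put $\mathbf X=\mathbf H\rtimes P$, so that $\mathbf X^F=X$.

**Step 3. A stable parabolic subgroup.** Let $B$ lie in the series of $(\mathbf S,\theta)$. Let $\mathbf L\supseteq\mathbf S$ be the $F$-stable Levi subgroup with coroots $\Phi^\vee\cap\mathbb Q\Psi$. Put $L=\mathbf L^F$, let $f\in kL$ be the idempotent of the series of $(\mathbf S,\theta)$, and put $N=N_X(\mathbf L,f)$. We claim that
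$$X=HN,\qquad H\cap N=L,\tag{3}$$
and that $N$ normalises a parabolic subgroup $\mathbf U\rtimes\mathbf L$ of $\mathbf H$.

Let $u\in P$. Since $u$ fixes $B$, we have ${}^u(\mathbf S,\theta)={}^g(\mathbf S,\theta)$ for some $g\in\mathbf H$. Then $g^{-1}F(g)$ stabilises $(\mathbf S,\theta)$, so it lies in $\mathbf L$. By Lang's theorem $g\in h\mathbf L$ for some $h\in H$, and then $h^{-1}u\in N$.

Conversely, for each $y\in N$, some element of $\mathbf Ly$ stabilises $(\mathbf S,\theta)$. If $y\in H$, this forces $y\in L$. This proves (3).

Let $\Gamma$ be the group induced on the cocharacter lattice of $\mathbf S$ by the stabiliser of $(\mathbf S,\theta)$ in $\mathbf X$. To obtain the parabolic subgroup, it suffices to find a $\Gamma$-invariant rational linear form that vanishes on $\Psi$ and on no coroot outside $\mathbb Q\Psi$.

Write $\Gamma=W(\Psi)\rtimes\Gamma_0$, where $\Gamma_0$ is the stabiliser of a positive system of $\Psi$. It is a 2-group. A generic $\Gamma_0$-invariant form vanishing on $\Psi$ has the required property, provided that
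$$\sum_{\gamma\in\Gamma_0}\gamma\alpha\notin\mathbb Q\Psi\quad\text{for all }\alpha\in\Phi^\vee\setminus\mathbb Q\Psi.$$
Let $\Phi_1$ be the irreducible component of $\Phi^\vee$ containing $\alpha$, and let $\Gamma_1$ be its stabiliser in $\Gamma_0$. Projecting to $\mathbb Q\Phi_1$, it suffices to show that $\beta=\sum_{\gamma\in\Gamma_1}\gamma\alpha$ is not in $\mathbb Q\Psi$.

- Suppose $\Phi_1$ has type $G_2$, $F_4$, $E_7$ or $E_8$. Each $\gamma\in\Gamma_1$ acts on $\Phi_1$ as an element $w\in W(\Phi_1)$. Since $Z_0=1$, the corresponding simple group is a direct factor of $\mathbf H$, and so $w$ fixes $\theta$. Thus $w\in W(\Psi)$. It preserves a positive system of $\Psi$, so $w=1$. Hence $\beta=|\Gamma_1|\alpha\notin\mathbb Q\Psi$.
- In the other types, the proper parabolic subsystem $\Phi'=\Phi_1\cap\mathbb Q\Psi$ has only classical components. Its closed subsystem $\Psi\cap\Phi_1$ has full rank, so it spans a sublattice of 2-power index in $\mathbb Z\Phi'=\mathbb Z\Phi_1\cap\mathbb Q\Psi$. As $\theta$ has odd order, it is trivial on $\mathbb Z\Phi'$. But $\theta(\beta)=\theta(\alpha)^{|\Gamma_1|}\ne1$.

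This proves the claim. So (D1) and (D2) apply with $\mathbf N=\mathbf LN$.

**Step 4. The source has order at most 2.** We combine endosplit resolutions (compare [Mi]) with representation spheres (compare [BY]).

The group $\Delta=\{(x,y)\in X\times N:xH=yH\}$ stabilises the open and closed subvariety $\mathbf Y$ of $\tilde{\mathbf Y}$. Put $C=B\,\mathrm G\Gamma_c(\mathbf Y,k)f$, and let $M$ be its only nonzero cohomology module. By (D1), the restriction of the $k\Delta$-module $M$ to $H\times L$ induces a Morita equivalence between $B$ and a block $c$ of $L$. In particular, $M$ is indecomposable and $c$ is $N$-stable.

Let $R$ be a vertex and $V$ a source of $M$. Brauer quotients of 2-permutation modules commute with duals and tensor products. So by (D2) and (D3), $C\otimes C^*$ is homotopy equivalent to $M\otimes M^*$, and this is a 2-permutation module. Hence $V$ is an endopermutation module.

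Since $V$ has vertex $R$, we have $(V\otimes V^*)(R)\ne0$. So $C(R)$ is not acyclic, and $R$ fixes a point $y\in\mathbf Y$.

The variety $\mathbf Y$ is smooth and $|R|$ is prime to its characteristic. Therefore $\dim(T_y\mathbf Y)^Q=d_Q$ for all $Q\le R$. Lift the representation $T_y\mathbf Y$ of $R$ to a complex representation $W$.

Let $\Sigma$ be the reduced cellular chain complex over $k$ of the one-point compactification of $W$, regarded as a finite $R$-CW complex. The $Q$-fixed points form a sphere of dimension $2d_Q$. So $\Sigma(Q)$ has cohomology $k$ in cohomological degree $-2d_Q$, and none in other degrees.

Thus (D3) applies to the complex $C\otimes C\otimes\Sigma$ of $kR$-modules. It shows that $M\otimes M$ is a permutation $kR$-module. So is its summand $V\otimes V$. Hence the Dade class of $V$ has order at most 2.

**Step 5. Passing to the quotient.** An element $(z,z')\in Z\times Z$ acts trivially on $\mathbf Y$ if $z=z'$, and without fixed points otherwise. This has two consequences. First, $\bar M=M/J(kZ)M$ induces a Morita equivalence between $k\bar H\bar B$ and $k\bar L\bar c$. Second, $R\cap(Z\times Z)$ acts trivially on $V$, so $\bar M$ is a summand of $\operatorname{Ind}_{\bar R}^{\bar\Delta}V$.

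A Morita bimodule for the identity components of two crossed products that extends to the diagonal subalgebra induces up to a Morita bimodule for the crossed products [Mar, Theorem 3.4]. So by (3), $\operatorname{Ind}_{\bar\Delta}^{\bar X\times\bar N}\bar M$ induces a Morita equivalence between $k\bar X\bar B$ and $k\bar N\bar c$.

Both equivalences have sources that are, up to conjugacy, summands of restrictions of $V$. Their classes have order at most 2. By (T2),
$$s(\bar X,\bar B)\le\tau(n^2)\,s(\bar N,\bar c).$$
Also by (T2), the block $\bar c$ of $\bar L$ has defect groups of order at most $n$, and it is controlled if $b$ is.

**Step 6. The Levi subgroup.** The group $[\mathbf L,\mathbf L]$ is simply connected. So $K=[\mathbf L,\mathbf L]^F$ is a direct product of groups $K_a$ permuted by $N$, each the fixed-point group of a Frobenius endomorphism of a simple, simply connected group. By the definition of $\mathbf L$, every block of $K$ covered by $c$ is a product of isolated blocks.

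Let $K'$ and $Z'$ be the images of $K$ and $O_2(Z(K))$ in $\bar L$. Then $|Z'|\le n$, and $K'/Z'=\prod_a\bar K_a$, where $\bar K_a=K_a/O_2(Z(K_a))$.

The quotient $\bar N/K'$ is solvable. So Lemmas 3.4 and 3.2 bound $s(\bar N,\bar c)$ in terms of $n$ and $w_D(\prod\bar K_a,\bigotimes c_a)$. Here $D\le\bar N$ has order at most $n^2$, the $(\bar K_a,c_a)$ are isolated pairs, and $\prod\delta(c_a)\le n$. If $b$ is controlled, so are the $c_a$, by Lemma 3.5.

Combine the factors of defect zero into a single factor, and apply Lemma 3.3 to it. At most $\log_2n$ other factors remain. Lemma 3.1(c) completes the proof. ∎

## 5. Controlled isolated blocks

An has classified the controlled 2-blocks of quasisimple groups (see [Ea, §3]). We derive directly the statements about isolated blocks that we need.

**Lemma 5.1.** *If $(\bar G,c)$ is an isolated pair and $c$ is controlled, then $c$ is unipotent.*

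*Proof.* Take $\mathbf H$ and $H$ as in Step 1 above. By Lemma 3.5, a block $B$ of $H$ lying over $c$ is controlled. Let $s$ be its semisimple label.

Suppose $c$ is not unipotent. Nontrivial isolated elements of odd order correspond to nodes with coefficient 3 or 5 in the extended Dynkin diagram. So $\Psi$ has one of the types
$$A_2,\quad2A_2,\quad3A_2,\quad A_5+A_2,\quad A_8,\quad2A_4,\quad E_6+A_2,$$
and $\mathbb Z\Psi$ has odd index in $\mathbb Z\Phi^\vee$. Let $\Psi_A$ be the union of the components of type $A$.

Choose $\chi\in\operatorname{Irr}(B)\cap\mathcal E(H,s)$ [CE, Theorem 9.12]. Every unipotent character of a linear or unitary group occurs in the Deligne–Lusztig character of the torus on whose cocharacter lattice Frobenius acts as a scalar. So by Jordan decomposition we can choose $(\mathbf S,\theta)$ such that:

- $\langle\chi,R_{\mathbf S}^{\mathbf H}\theta\rangle\ne0$;
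- for each component of $\Psi_A$, the least power of $F$ stabilising its span acts there as an odd scalar.

The group $\mathbb Z\Psi_A\otimes\{\pm1\}$ embeds in $\mathbf S$. Let $R$ be its subgroup of $F$-fixed points. Then $R$ projects onto the summand belonging to each component.

For $a\ge3$, the group $S_a$ acts faithfully on the root lattice of $A_{a-1}$ modulo 2. So no nontrivial element of $W(\Psi_A)$ centralises $R$. In particular $W_0=W(\Psi_A)^F$, which contains $S_3$, acts faithfully on $R$.

Put $\mathbf C=C^\circ_{\mathbf H}(R)$. We claim that some block $e_0$ of $\mathbf C^F$ contains a constituent of $R_{\mathbf S}^{\mathbf C}\theta$ and satisfies $\operatorname{Br}_R(B)e_0=e_0$.

To see this, let $x\in R$. The generalised decomposition map $d^x$ commutes with Lusztig restriction [CE, Theorem 21.4], and ${}^*R_{\mathbf S}^{\mathbf H}\chi$ involves only characters of odd order. Therefore
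$$\langle d^x\chi,R_{\mathbf S}^{C^\circ_{\mathbf H}(x)}\theta\rangle=\langle\chi,R_{\mathbf S}^{\mathbf H}\theta\rangle/|\mathbf S^F|_2\ne0.$$
By Brauer's second main theorem, some constituent of $R_{\mathbf S}^{C^\circ_{\mathbf H}(x)}\theta$ lies in a block occurring in $\operatorname{Br}_x(B)$. Repeat the argument with that constituent, running through generators of $R$. This proves the claim.

The index of $\mathbf C^F$ in $C_H(R)$ is a power of 2. So a unique block $e$ of $C_H(R)$ covers $e_0$, and $(R,e)$ is a $B$-Brauer pair. We show that $W_0$ fixes $e_0$.

If $\Psi=\Psi_A$, then $\theta$ has trivial stabiliser in the Weyl group of $\mathbf C$. By (D1), its series in $\mathbf C^F$ is a single block, which is therefore $W_0$-stable.

In type $E_6+A_2\subset E_8$, each root outside $E_6$ pairs to $\pm1$ with some coroot of $A_2$. So $\mathbf C$ is the Levi subgroup of type $E_6$. The constituents of $R_{\mathbf S}^{\mathbf C}\theta$ are unipotent characters multiplied by the linear character extending $\theta$. They are all $W_0$-stable, since $W_0$ fixes $\theta$ and has representatives centralising $[\mathbf C,\mathbf C]$.

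In both cases $S_3\le\operatorname{Aut}_H(R,e)$. This contradicts the fact that $B$ is controlled. ∎

The use of duality in the next lemma follows [Ke, CEKL].

**Lemma 5.2.** *Let $L$ have index 2 in $G$, and let $b$ be a $G$-stable block of $L$. Suppose that, as a block of $G$, it has a dihedral defect group $D$ of order 8, with $Q=D\cap L$ a Klein four group. Suppose also that $b$ is fixed by the map $\sum a_gg\mapsto\sum\sigma(a_g)g^{-1}$ for some automorphism $\sigma$ of $k$. Then $s(G,b)$ is bounded by an absolute constant.*

*Proof.* We use the following observation twice.

$(*)$ Let $Y_0$ have index 2 in $Y$, and let $U$ be an indecomposable $kY$-module not induced from $Y_0$. Then every indecomposable summand $U_0$ of $U|_{Y_0}$ is $Y$-stable.

Indeed, otherwise the natural composite $\operatorname{Ind}U_0\to U\to\operatorname{Ind}U_0$ would be invertible. Its matrix over $Y_0$ has identity diagonal entries and non-isomorphisms off the diagonal.

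Let $Z(D)=\langle z\rangle$. Choose a source idempotent $i\in(kL)^D$ of $kGb$, and a source idempotent $j\in(kL)^Q$ of $kLb$ that is a summand of $i$. Put $A=ikGi$.

**Brauer quotients.** The idempotent $\operatorname{Br}_z(i)$ is a source idempotent of a block of $C_G(z)$ with defect group $D$. This block is nilpotent, because every nontrivial automorphism of odd order of a subgroup of $D$ moves $z$. By (T1) and Lemma 3.2, $A(\langle z\rangle)=kD$. In particular, $\operatorname{Br}_z(i)$ is primitive in $kC_G(z)$.

Let $u\neq z$ be an involution in $D$, and put $E=\langle u,z\rangle$. Decompose $i$ into orthogonal primitive idempotents $i'$ of $A^E$. By $(*)$, each $k[G\times E]$-module $kGi'$ is $D$-stable. So $\operatorname{Br}_u(i')\ne0$ implies $\operatorname{Br}_{uz}(i')\ne0$. Such an $i'$ has defect group $E$, and hence $\operatorname{Br}_z(i')\ne0$. Only one $i'$ has this last property.

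Thus $\operatorname{Br}_u(i)$ is $E$-local in $kC_G(u)$. Modulo $\langle u\rangle$, its block has defect group $C_2$ or $C_2^2$. By (T1) and Lemmas 3.1(a) and 3.2, $\dim A(\langle u\rangle)\le88$.

Take a $D\times D$-stable basis of $A$. Every element of a non-free orbit is fixed by a pair $(u,v)$ of $G$-conjugate involutions. By (1), applied in $kC_G(u)$, each such pair fixes at most 88 basis elements. So $A$ is the direct sum of a free $k[D\times D]$-module and one of bounded dimension.

**Simple modules.** The other four-subgroup of $D$ meets $L$ in $\langle z\rangle$, so $G$ induces no automorphism of order 3 on it. By Brauer's theory of dihedral blocks, $kGb$ has at most two simple modules. They correspond to the $G$-orbits of simple $kLb$-modules.

By (T1), exactly one simple $kLb$-module is $G$-stable, and its extension $S_0$ to $G$ has $\dim jS_0=1$. Any other simple $kGb$-module is $\operatorname{Ind}_L^GT$ with $\dim jT\le2$.

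Since $\operatorname{Br}_z(i-j)=0$, we have $iS_0|_{\langle z\rangle}\cong k\oplus(\text{free})$. So the $kD$-module $iS_0$ has a unique indecomposable summand $V$ of odd dimension. It is a source of $S_0$.

Let $E$ be either four-subgroup of $D$. An indecomposable non-projective $kE$-module is either some $\Omega^a(k)$, or has even dimension and rank variety a single line. The only $D$-stable line is that of $z$. By $(*)$ and the shape of $V|_{\langle z\rangle}$, we get $V|_E\cong\Omega^a(k)\oplus(\text{free})$ for some $a$.

The $\sigma$-twisted dual of $S_0$ is isomorphic to $S_0$. So the twisted dual of $V$ is $N_G(D)$-conjugate to $V$. As $N_G(D)$ normalises both four-subgroups, this gives $a=-a=0$. By (T3), $\dim V$ is bounded.

**Conclusion.** Each simple $kGb$-module $S$ is a summand of $kGi\otimes_{kD}W$ for some $W$ of bounded dimension. For $S_0$, some indecomposable summand $W$ of $iS_0$ works, and it is necessarily a source. For $\operatorname{Ind}_L^GT$, take $W=\operatorname{Ind}_Q^D jT$.

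So $iS$ is a summand of $A\otimes_{kD}W$, and its non-projective part has bounded dimension. The nilpotent ideal $A_1^D$ of $A^D$ maps onto $\operatorname{End}_k(iS)_1^D$, so $iS$ has no nonzero projective summand. Thus $\dim iS$ is bounded.

The Cartan invariants $c_{SS'}$ of $kGb$ are bounded by (T1), since $|G:L|=2$. Hence $\dim A=\sum_{S,S'} c_{SS'}\dim iS\,\dim iS'$ is bounded. ∎

**Proposition 5.3.** *For controlled isolated pairs $(\bar G,c)$, the number $w_n(\bar G,c)$ is bounded in terms of $n$.*

*Proof.* By Lemmas 5.1 and 3.3, we may assume that $c$ is unipotent and has positive defect.

If $c$ is principal, the centre of a Sylow 2-subgroup is strongly closed. Goldschmidt's classification of simple groups with a strongly closed abelian 2-subgroup [Go] then gives $\bar G=\mathrm{PSL}_2(q)$ with $q\equiv\pm3\pmod8$. Here we allow $q=3$.

Suppose $c$ is not principal. By [CE, Theorem 21.14] and [En], $\mathbf G$ has type $E_7$ or $E_8$, and $c$ is the block of the constituents of $R_{\mathbf L}^{\mathbf G}\lambda$. Here $\mathbf L$ has type $E_6$ or ${}^2E_6$, according as $q\equiv1$ or $3\pmod4$. The character $\lambda$ is one of its two cuspidal unipotent characters labelled by a primitive cube root of unity.

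In type $E_8$, the Brauer pair given by $O_2(Z(\mathbf L)^F)$ and $\lambda$ has as automiser the relative Weyl group, which is dihedral of order 12. So $c$ is not controlled.

In type $E_7$, the defect groups of $c$ are dihedral of order $(q^2-1)_2/2$. In the adjoint group they are dihedral of twice that order ([En]; see also [Mac]). A controlled block with nonabelian dihedral defect groups is nilpotent, whereas nilpotent blocks of quasisimple groups have abelian defect groups [AE]. So again $q\equiv\pm3\pmod8$.

In both remaining cases $q$ is not a square. So the adjoint group $\bar G.2$ contains every 2-subgroup of $\operatorname{Aut}(\bar G)$. By Lemma 3.1(a), $w_n(\bar G,c)\le s(\bar G.2,c)$.

It remains to check the duality hypothesis of Lemma 5.2. For the principal block take $\sigma=1$. In type $E_7$, the values of $\lambda$ lie in $\mathbb Q(\sqrt{-3})$ [Ge]. On this field, complex conjugation is the Frobenius automorphism at 2. Lusztig induction commutes with Galois automorphisms, so we may take $\sigma(a)=a^2$. ∎

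## 6. Proof of Theorems A and B

We prove both theorems together. For Theorem A, let $\mathcal C$ be the class of controlled blocks. For the nontrivial direction of Theorem B, let $\mathcal C$ be the class of all blocks.

In both cases, $w_{n^2}$ is bounded in terms of $n$ on the isolated pairs in $\mathcal C$ with $\delta\le n$. In the first case this is Proposition 5.3. In the second it follows from the hypothesis and Lemma 3.1(a).

**Proposition 6.1.** *Let $L$ be quasisimple with centre of odd order, and let $b\in\mathcal C$ be a block of $L$ with $\delta(b)\le n$. Then $w_n(L,b)$ is bounded in terms of $n$.*

*Proof.* Since $w_n(L,b)\le|L|$, we may discard finitely many groups. By Lemma 3.3, we may assume that $b$ has positive defect. The classification of finite simple groups leaves four cases.

*Alternating groups $A_m$ with $m\ge8$.* By Lemma 3.1(a), $w_n(L,b)\le s(S_m,B)$, where $B$ covers $b$. This is bounded, since Puig's conjecture holds for blocks of symmetric groups [Pu2].

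*Lie type in characteristic 2.* The defect groups are Sylow subgroups [CE, Theorem 6.18]. So only finitely many groups occur for each $n$.

*Ree groups ${}^2G_2(q)$.* The outer automorphism group has odd order, so $w_n(L,b)\le s(L,b)$. Non-principal blocks have elementary abelian defect groups of order at most 4, and (T1) applies. The principal blocks are source algebra equivalent for all $q$, by work of Landrock–Michler and Okuyama; see [KMN, §1].

*Other groups of Lie type in odd characteristic.* Automorphisms lift to the universal cover. Inflation through a central subgroup of odd order does not change a block algebra. So we may assume $L=\bar G$ and apply Proposition 4.1. ∎

**Proposition 6.2.** *For all $m$ and $n$, the numbers $w_n(N,b)$ are bounded as $b$ ranges over the blocks in $\mathcal C$ with $\delta(b)\le m$.*

*Proof.* We use induction on $m$, for all $n$ simultaneously. The case $m=1$ is Lemma 3.3.

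Let $P$ act on $N$ and fix $b$, with $|P|\le n$. Put $G=N\rtimes P$. Then $b$ is also a block of $G$, with a defect group $D$ of order at most $mn$. By Lemma 3.1(a), it suffices to bound $s(G,b)$.

We first make two reductions. They preserve $|G:N|$, the orders of the defect groups, and the fact that $b$ is a $G$-stable block of $N$ in $\mathcal C$.

**First reduction.** Let $H\trianglelefteq G$ with $H\le N$, and let $c$ be a block of $H$ covered by $b$. Write $G_c$ and $N_c$ for its stabilisers. Then $G=NG_c$. Replacing $(G,N,b)$ by $(G_c,N_c,bc)$ preserves both source algebras. So we may assume:

(i) every such $c$ is $G$-stable.

**Second reduction.** Choose such an $H$ maximal subject to $c$ having defect zero, and write $kHc=\operatorname{End}_k(U)$. Fong's second reduction gives a central extension $\hat G$ of $G/H$ by a group $C$ of odd order, a block $e$ of $C$, and a $G/H$-graded isomorphism
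$$kGc\cong kHc\otimes k\hat Ge.$$

The Morita bimodule $U\otimes k\hat Ge$ is induced from the module $U$ for $G\times_{G/H}\hat G$. The restriction of $U$ to any 2-subgroup is an endopermutation module. The same statements hold for all subgroups between $H$ and $G$.

So (T2) applies. The corresponding block $\hat b$ of $\hat N$ lies in $\mathcal C$, and by Lemma 3.3,
$$s(G,b)\le w_{mn}(H,c)\,s(\hat G,\hat b)\le\tau(mn)\,s(\hat G,\hat b).$$
Replace $(G,N,b)$ by $(\hat G,\hat N,\hat b)$. The correspondence between blocks of intermediate normal subgroups is equivariant and preserves defect zero. So (i) still holds, and the maximality of $H$ gives:

(ii) if $H\trianglelefteq G$, $H\le N$, and $b$ covers a block of $H$ of defect zero, then $H\le Z(G)$.

**Case 1: $O_2(N)\ne1$.** Put $Z=Z(O_2(N))$ and $H=C_N(Z)$, and let $c$ be the block of $H$ covered by $b$. Then $|Z|\le m$ and $|G:H|\le n\cdot m!$. By Lemmas 3.1(b) and 3.2,
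$$s(G,b)\le|G:H|\,|Z|\,w_{mn}(H/Z,\bar c).$$
The block $\bar c$ lies in $\mathcal C$ by Lemma 3.5, and $\delta(\bar c)<m$. So induction applies.

**Case 2: $O_2(N)=1$.** By (ii), the Fitting subgroup of $N$ is central. Let $E$ be the product of the components $L_1,\dots,L_t$ of $N$. Their centres have odd order. So we may identify the block of $E$ covered by $b$ with a block $b_1\otimes\dots\otimes b_t$ of $\prod L_a$. Each $b_a$ lies in $\mathcal C$, by Lemma 3.5(a).

By (i), the product of those $L_a$ for which $b_a$ has defect zero is normal in $G$. By (ii), there are no such components. Hence $2^t\le m$.

Let $N_1$ be the kernel of the action of $N$ on the set of components. It is normal in $G$, of index at most $n\cdot t!$. Since $C_N(E)=Z(N)$ and the outer automorphism groups of simple groups are solvable, $N_1/E$ is solvable. Lemmas 3.4 and 3.1(c) give
$$s(G,b)\le\kappa(mn,n\cdot t!)\prod_{a=1}^tw_{mn}(L_a,b_a).$$
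This is bounded by Proposition 6.1. ∎

Let $b\in\mathcal C$ be a block of a group $N$ with $\delta(b)\le n$. Then $s(N,b)\le w_n(N,b)$. So Propositions 6.2 and 2.1 give Theorem B and the first assertion of Theorem A. The second assertion of Theorem A follows in the same way, after applying Lemma 3.4 with $t=1$. ∎
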